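\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Et}{\tilde E}
\newcommand{\Einf}{E^\infty}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ack}{\mathrm{Ack}}

\title{Undecidability and Ackermann-Completeness\\ of Nash Flows Over Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the deterministic queueing model, selfish agents enter a network at a constant rate and travel to a common destination, waiting in a queue at every overloaded link. Equilibria exist, their travel times are unique, and they reach a steady state in finite time.

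Can these travel times be computed? To our knowledge, no hardness result and no general bound on the running time was known.

We determine the complexity of the problem. It is undecidable whether the equilibrium travel time equals a given integer, and whether a given link is ever used. Approximating the travel time is possible, but it is Ackermann-complete, so no algorithm for it has primitive recursive running time. Both lower bounds already hold for the steady state of an acyclic network whose capacity suffices for the demand. The upper bound turns an induction on hyperplanes, due to Olver, Sering and Vargas Koch, into an algorithm.
\end{abstract}

\section{Introduction}

A traffic model is used by computing its equilibrium and reading off a prediction. For static nonatomic congestion games this is routine, because equilibria minimize a convex potential. We ask what happens when congestion changes over time.

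\paragraph{The deterministic queueing model.}
In Vickrey's model~\cite{Vic69}, a link consists of a queue that is served at a fixed rate, followed by a fixed delay. Infinitesimal agents appear at a source $s$ at a constant rate and want to reach a sink $t$. In a \emph{dynamic equilibrium}, or \emph{Nash flow over time}, each of them takes a quickest route, given the queues it will meet.

The qualitative theory is well developed. Koch and Skutella~\cite{KS11} described the derivative of an equilibrium by a static object, called a thin flow. Cominetti, Correa and Larr\'e~\cite{CCL15} used this to prove existence. Cominetti, Correa and Olver~\cite{CCO22} showed that all queues become constant after finite time if the inflow does not exceed the minimum cut capacity. Olver, Sering and Vargas Koch proved that travel times are unique~\cite{OSV21}, and that approximate equilibria converge to the exact one~\cite{OSV26}.

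\paragraph{Computing equilibria.}
Much less is known about algorithms. The standard method~\cite{KS11} extends the equilibrium one linear phase at a time. A single phase can be computed efficiently in series-parallel networks~\cite{Kai22}. But the method may need exponentially many phases~\cite{CCO22}, and it comes with no guarantee of termination.

This does not rule out a shortcut, and for the steady state there is a partial one. The final queue lengths form an optimal solution of a linear program~\cite{CCO22}, so they are easy to find when the optimum is unique. How to identify them otherwise was left open in~\cite{CCO22}. Dahlmeier, Paschmanns, Ritter and Skorupinski~\cite{DPRS26} recently characterized the instances in which the program fails to determine the travel time. They also showed that \emph{optimizing} the steady state by buying capacity is NP-hard, using a perturbation to avoid those instances.

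We study the basic evaluation problem. Given a network and a departure time, how hard is it to compute the equilibrium travel time? We know of no earlier lower bound, not even NP-hardness, and of no earlier upper bound on the time required.

\paragraph{Our results.}
We answer this question for both exact and approximate computation.
\begin{itemize}
\item It is undecidable whether the travel time equals a given integer.
\item Approximating the travel time to within an additive constant is complete for the class \textsc{Ackermann}. In particular it is possible, but not in polynomial time, nor in time bounded by any tower of exponentials of fixed height. No complexity assumption is needed.
\end{itemize}
Both lower bounds hold for the steady-state travel time. So the gap left by the linear program of~\cite{CCO22} cannot be closed.

Our starting point is the main idea of~\cite{OSV26}. An equilibrium follows a vector field that is constant on the cells of a hyperplane arrangement. At any moment it is either far from some hyperplane, which can then be ignored for a while, or close to all of them, and hence close to a steady state. This permits an induction on the number of hyperplanes. In~\cite{OSV26} the induction gives a qualitative stability theorem. We use it as a recursive algorithm. Each level of the recursion iterates the precision requirement of the level below, which produces Ackermann's function. The lower bound shows that this growth is unavoidable: we build networks in which convergence to a steady state is nested to any desired depth.

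\medskip
Undecidability is known for general systems with piecewise constant derivatives~\cite{AMP95}, which can perform infinitely many steps in finite time~\cite{AM98}. It is also known for stability of the Skorokhod problem~\cite{GK10}. We borrow from these works the plan of simulating a machine, and of speeding it up geometrically. Our difficulty is that the vector field cannot be chosen freely. It has to come from a single-commodity network, where a potential function drives every trajectory to rest.

For comparison, unique solutions of differential inclusions are computable in great generality, by a search that gives no time bound~\cite{CG09}, and Lipschitz differential equations are PSPACE-complete~\cite{Kaw10}. If agents react only to current queues, then single-sink equilibria can be computed exactly by a finite algorithm, and several related decision problems are NP-hard~\cite{GH23}.

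\section{Model and preliminaries}

An instance consists of a directed graph $(V,E)$, possibly with parallel arcs, a source $s$, a sink $t$, capacities $\nu_e$, transit times $\tau_e$ and an inflow rate $u_0$. All numbers are positive rationals. Every node is reachable from $s$ and can reach $t$. We write $\|\cdot\|$ for the maximum norm, $a^+=\max\{a,0\}$ (entrywise for vectors), and $f^{(n)}$ for the $n$-th iterate of $f$. We also put
\[
H(a)=\{0\}\ \text{ for } a<0,\qquad H(0)=[0,1],\qquad H(a)=\{1\}\ \text{ for } a>0 .
\]

\subsection{Equilibrium trajectories}

The network is empty at time $0$. The \emph{label} $\ell_v(\theta)$ is the earliest time at which an agent leaving $s$ at time $\theta$ can reach $v$ in equilibrium. The \emph{travel time} is $\ell_t(\theta)-\theta$. We only need the standard description of equilibria in terms of labels.

For $l\in\R^V$, the \emph{gap} of an arc $e=vw$ is $g_e(l)=l_w-l_v-\tau_e$. The arc is \emph{active} if its gap is nonnegative, \emph{tight} if it is zero, and \emph{queued} if it is positive. The active arcs form an acyclic graph. We call $l$ \emph{valid} if every node is reachable from $s$ by active arcs and every queued arc lies on an active $s$-$t$-path. Let $\Omega$ be the set of valid vectors. The signs of the gaps partition $\R^V$ into \emph{cells}, and $\Omega$ contains the closure of every cell that it meets.

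A \emph{thin flow} at $l\in\Omega$ is a pair $(x,\mu)$, where $x$ is a static $s$-$t$-flow of value $u_0$ on the active arcs, $\mu_s=1$, and for $w\ne s$,
\[
\mu_w=\min_{e=vw\text{ active}}\rho_e,\qquad
\rho_e=\begin{cases}x_e/\nu_e&\text{if $e$ is queued,}\\ \max\{\mu_v,x_e/\nu_e\}&\text{if $e$ is tight.}\end{cases}
\]
The minimum must be attained by every arc with $x_e>0$. Let $\kappa=\max\{1,u_0/\min_e\nu_e\}$.

\begin{theorem}[\cite{KS11,CCL15,OSV21}]\label{thm:known}
Every $l\in\Omega$ has a thin flow. Its component $\mu=:X(l)$ is unique and has entries in $(0,\kappa]$. The labels of dynamic equilibria are exactly the Lipschitz curves $\ell$ in $\Omega$ that start at the vector of $\tau$-distances from $s$ and satisfy $\ell'=X(\ell)$ almost everywhere. There is exactly one such curve.
\end{theorem}

This curve is the \emph{equilibrium trajectory}. In every equilibrium and for almost every $\theta$, the rates $x_e$ at which agents departing at time $\theta$ use the arcs form a thin flow together with $\ell'(\theta)$.

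A Lipschitz function has derivative zero almost everywhere on its zero set. Hence $\ell_v'=\ell_w'$ at almost every time at which $e=vw$ is tight. The thin flow conditions give, almost everywhere,
\begin{equation}\label{eq:relayform}
x_e=\nu_eh_e\ell_w'\quad\text{with}\quad h_e\in H(g_e(\ell))\qquad\text{for all } e=vw .
\end{equation}
We use the converse to verify equilibria, allowing an arbitrary time parameter $\xi$.

\begin{lemma}\label{lem:verify}
Let $\ell:[\xi_0,\infty)\to\R^V$ be Lipschitz, with all derivatives bounded below by a positive constant. Suppose that no arc is queued at $\ell(\xi_0)$. Suppose also that for almost every $\xi$ there is an $s$-$t$-flow $x$ of value $u_0\ell_s'(\xi)$ that satisfies \eqref{eq:relayform} and enters every node other than $s$. Then $\ell$ becomes the equilibrium trajectory once we subtract $\ell_s(\xi_0)$ from all labels and use $\theta=\ell_s$ as the parameter.
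\end{lemma}
\begin{proof}
The flow uses only active arcs, uses all queued arcs, and reaches every node. So $\ell(\xi)\in\Omega$ almost everywhere, and hence everywhere. A valid vector with no queued arcs and with $l_s=0$ is the vector of $\tau$-distances. The change of parameter is bi-Lipschitz and divides both $x$ and $\ell'$ by $\ell_s'$. After it, almost everywhere, every active arc $e=vw$ has $\rho_e=\ell_w'$. So $(x,\ell')$ is a thin flow, and Theorem~\ref{thm:known} applies.
\end{proof}

\paragraph{Generalized subnetworks.}
Adapting the terminology of~\cite{OSV21,OSV26}, a \emph{generalized subnetwork} is a pair $(\Et,\Einf)$ with $\Einf\subseteq\Et\subseteq E$. A trajectory \emph{stays in} it on an interval if, throughout the interval, the arcs of $\Einf$ are queued and the arcs outside $\Et$ are inactive. Only the hyperplanes $\{g_e=0\}$ with $e\in\Et\setminus\Einf$ can then be met.

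\subsection{Ackermannian complexity}

Let $A_0(n)=n+1$, $A_{j+1}(n)=A_j^{(n+1)}(1)$ and $\Ack(n)=A_n(n)$. An algorithm runs in \emph{Ackermannian time} if it takes at most $\Ack(p(n))$ steps on inputs of size $n$, for some primitive recursive $p$. The corresponding class of decision problems is \textsc{Ackermann}. Hardness is defined by primitive recursive many-one reductions, and a hard problem has no primitive recursive algorithm~\cite{Sch16}.

A \emph{counter machine} has finitely many counters, initially zero, and finitely many instructions. An instruction either increments a counter and jumps, or branches on whether a counter is zero and decrements it if it is not. There is one halting instruction, which is not the initial one and which jumps to itself. Counter machines simulate Turing machines with elementary overhead, and their halting problem is undecidable~\cite{Min67}.

\section{Technical overview}

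\subsection{The main results}

Let \textsc{Travel Time} be the following promise problem. Given an instance with integer data and integers $\theta,T\geq 0$, distinguish $\ell_t(\theta)-\theta\ge T$ from $\ell_t(\theta)-\theta\le T-1$.

\begin{theorem}\label{thm:approx}
Given an instance and rationals $\theta\ge0$ and $\eps>0$, the vector $\ell(\theta)$ can be computed to within $\eps$ in Ackermannian time. The problem \textsc{Travel Time} is \textsc{Ackermann}-complete.
\end{theorem}

\begin{theorem}\label{thm:exact}
Given an instance with integer data and integers $\theta,T$, it is undecidable whether $\ell_t(\theta)-\theta=T$. It is also undecidable whether a given arc carries a positive amount of flow in equilibrium.
\end{theorem}

In the hard instances for both theorems, the graph is acyclic, $u_0$ equals the minimum cut capacity, and the travel time is constant from time $\theta$ on. The given arc carries the same flow in every equilibrium.

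\subsection{Proof overview of the upper bound}

In Section~\ref{sec:upper} we fix an integer $K$ whose encoding length is polynomial in that of the instance. Define
\[
f_0(n)=K^4n,\qquad f_j(n)=N\cdot f_{j-1}^{(N)}(1)\quad\text{where } N=K^4n .
\]
The statement we prove by induction is the following.

\begin{theorem}\label{thm:follow}
There is a procedure $\textsc{Follow}(\Et,\Einf,l,T,n)$, for rational $0<T\le n$, with the following property. Let $j=|\Et\setminus\Einf|$. If the equilibrium trajectory stays in $(\Et,\Einf)$ on $[\theta_0,\theta_0+T]$ and $\|l-\ell(\theta_0)\|\le T/f_j(n)$, then the procedure returns a point within $T/n$ of $\ell(\theta_0+T)$. Its running time is elementary in $f_j(n)$ and the size of its input.
\end{theorem}

The procedure cuts the interval into $N$ periods. If a period starts far from some hyperplane, it drops that hyperplane and recurses. Otherwise it moves to a nearby point that lies on all $j$ hyperplanes, and follows a straight line for all of the remaining time. This last step lets it pass over infinitely many phases at once.

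\subsection{Proof overview of the lower bounds}

We work with an intermediate model.

\begin{definition}
A \emph{relay system} is given by a rational $d\times d$ matrix $R$ and rational vectors $b$ and $z(0)$. A \emph{solution} is a Lipschitz curve $z:[0,\infty)\to\R^d$, together with a measurable $h$, such that almost everywhere
\[
z'=b-Rh,\qquad h_i\in H(z_i)\ \text{ for all } i .
\]
The matrix $R$, and the system, are \emph{dissipative} if $DR+R^\top D$ is positive definite for some positive diagonal matrix $D$. We regard a rational such $D$ as part of the data.
\end{definition}

\paragraph{Part I: From relays to networks.}
Every dissipative relay system that comes to rest can be run, exactly, inside an equilibrium.

\begin{theorem}\label{thm:embed}
Let a dissipative relay system and $o\in\Z^d$ be given. Suppose that the system has a solution $z$ that is constant on $[4,\infty)$ and satisfies $\ip oz=0$ on $[0,1]$. From the system and $o$ we can compute, in primitive recursive time, an acyclic instance with $u_0$ equal to the minimum cut capacity, an arc $e^*$, and rationals $T_0$ and $\gamma>0$, such that
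\[
\ell_t(\theta)-\theta=T_0-\gamma\max_{\xi\ge0}\ip o{z(\xi)}\qquad\text{for all }\theta\ge5 .
\]
In every equilibrium, $e^*$ is used if and only if this maximum is positive.
\end{theorem}

The network has nodes for the lattice points $p$ of a large ball in $\R^d$, and the label of such a node records $\ip pz$. Most arcs are permanently queued, so they impose linear equations on the derivatives of the labels. Dissipativity is what allows us to obtain the right equations with nonnegative capacities.

\paragraph{Part II: Computing with relays.}

\begin{theorem}\label{thm:machine}
From a counter machine we can compute an integer $g\geq 1$, and from the machine and any $k\ge0$ we can compute a dissipative relay system and a vector $o$, all in primitive recursive time. The system has a solution $z$ as in Theorem~\ref{thm:embed} such that $\max_\xi\ip o{z(\xi)}$ is
\begin{enumerate}
\item[(i)] zero if the machine never halts,
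\item[(ii)] positive if it halts, and
\item[(iii)] at least $81^{-(2k+1)}$ if it halts within $\Ack(k)/(3g)$ steps.
\end{enumerate}
\end{theorem}

Two relays spiralling into their steady state give a clock that ticks infinitely often in finite time. We simulate one step of the machine per tick, at a geometrically shrinking scale. If the machine halts after $T$ steps, this leaves a trace whose size is exponentially small in $T$. It remains to amplify the trace. One tick can multiply it by a constant, provided the tick is at least as long as the trace is large. We therefore need a long sequence of ticks whose lengths keep up with the trace. Nesting $k+1$ clocks provides such a sequence with about $\Ack(k)$ terms.

\section{Proof of the upper bound}\label{sec:upper}

\subsection{Some basic bounds}

Once we fix the support of a thin flow and the terms that attain each minimum and maximum, its defining conditions are linear. So every cell of $\Omega$ has a thin flow of polynomial encoding length, and one can be found by enumeration.

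Below, $K\ge2\kappa+4$ denotes the integer $2^{q(\text{size of the instance})}$, for a sufficiently large fixed polynomial $q$. The next lemma plays the role of the hyperplane separation lemma of~\cite{OSV26}. Its proof is in the appendix.

\begin{lemma}\label{lem:snap}
Let $l\in\Omega$ and $F\subseteq E$, and suppose that $|g_e(l)|\le r\le1/K$ for all $e\in F$. Then the closure of the cell of $l$ contains a point $c$ with $\|c-l\|\le Kr$ at which all arcs of $F$ are tight.
\end{lemma}

\subsection{Close to a steady state}

The following lemma is a version of the steady-state theorem of~\cite{OSV21}, and it uses a potential of the kind introduced in~\cite{CCO22,OSV21}. We give a direct proof because we need to control the constant.

\begin{lemma}\label{lem:tube}
Let $c\in\Omega$ and $\lambda=X(c)$. Suppose that for every arc $e$ that is not tight at $c$, the gap $g_e(\ell(\theta))$ has the sign of $g_e(c)$ throughout $[\theta_0,\theta_1]$. Then on this interval,
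\[
\|\ell(\theta)-c-(\theta-\theta_0)\lambda\|\le K\|\ell(\theta_0)-c\| .
\]
\end{lemma}
\begin{proof}
Let $\delta=\|\ell(\theta_0)-c\|$, and let $F$ be the set of arcs that are tight at $c$. Take a thin flow $(y,\lambda)$ at $c$ of polynomial encoding length, and put $h^*_e=y_e/(\nu_e\lambda_w)\in[0,1]$ for $e=vw$. By the thin flow conditions, an arc $e\in F$ has $h_e^*=1$ if $\lambda_w>\lambda_v$, and $h_e^*=0$ if $\lambda_w<\lambda_v$. Define
\[
\Phi(\theta)=\sum_{e\in F}\nu_e\bigl(g_e(\ell(\theta))^+-h_e^*\,g_e(\ell(\theta))\bigr)\ \ge\ 0 .
\]
We discard a null set of times, write $\mu=\ell'(\theta)$, and take $x$ and $h$ from \eqref{eq:relayform}. We have $h_e=h_e^*$ outside $F$, so $\Phi'=\sum_{e=vw}\nu_e(h_e-h_e^*)(\mu_w-\mu_v)$.

Put $r_v=\mu_v/\lambda_v$. Add an arc $ts$ with $x_{ts}=y_{ts}=u_0$, so that $x$ and $y$ are circulations. We evaluate
\[
Q=\sum_{e=vw}(x_e/r_w-y_e)(r_w-r_v)
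\]
in two ways. First, $\sum y_e(r_w-r_v)=0$ and $\sum x_e\log(r_v/r_w)=0$. Hence $Q=-\sum x_e\psi(r_v/r_w)$, where $\psi(a)=a-1-\log a$ is positive for $a\ne1$. Second, the added arc contributes nothing to $Q$, since $r_s=1$. Every other arc contributes $\nu_e(h_e-h_e^*)(\mu_w-\mu_v+r_v(\lambda_v-\lambda_w))$. Therefore
\begin{equation}\label{eq:diss}
-\Phi'=\sum_{e=vw}x_e\,\psi(r_v/r_w)+\sum_{e=vw\in F}\nu_er_v(h_e-h_e^*)(\lambda_v-\lambda_w),
\end{equation}
and every term on the right is nonnegative.

Call a time \emph{good} if $\Phi'=0$. Arcs that are tight at $\ell(\theta)$ do not contribute to $\Phi'$, so $\Phi'$ is always a rational of polynomial encoding length. Also $\Phi(\theta_0)\le2\delta\sum_e\nu_e$. So the times that are not good have total measure $B\le K_0\delta$, where $K_0$ has polynomial encoding length.

At a good time all terms in \eqref{eq:diss} vanish. This has two consequences.
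\begin{enumerate}
\item[(a)] The ratio $r$ is constant along arcs that carry flow. So $\mu_w=\lambda_w$ whenever $x$ enters $w$.
\item[(b)] Every arc $e=vw\in F$ with $\lambda_w>\lambda_v$ has $h_e=1$.
\end{enumerate}
Let $d(\theta)=\ell(\theta)-c-(\theta-\theta_0)\lambda$. We bound $d$ from both sides, using $\|d'\|\le\kappa$.

At a good time we have $\mu\ge\lambda$, by induction along the active arcs. Indeed, suppose $w\neq s$ receives no flow, and let $e=vw$ be active. Then $h_e=0$, so $e$ is tight and belongs to $F$. By (b), $\mu_w=\mu_v\ge\lambda_v\ge\lambda_w$. It follows that $d_w\ge-\delta-\kappa B$ for all $w$.

For the other side, fix $w\ne s$ and an arc $e=vw$ that attains the minimum defining $\lambda_w$. We claim that $h_e=1$ at every good time with $d_w>d_v$. This is clear if $e$ is queued at $c$, and it follows from (b) if $e\in F$ and $\lambda_w>\lambda_v$. In the remaining case $e\in F$ and $\lambda_w=\lambda_v$, so $g_e(\ell)=d_w-d_v>0$. By (a), $d_w'=0$ at all such times. Hence $\sup d_w\le\max\{\delta,\sup d_v\}+\kappa B$. The chosen arcs lead back to $s$, and $d_s$ is constant. So $\|d\|\le\delta+|V|\kappa B\le K\delta$.
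\end{proof}

\subsection{The induction on hyperplanes}

\begin{proof}[Proof of Theorem~\ref{thm:follow}]
Let $F=\Et\setminus\Einf$, $N=K^4n$, $\Delta=T/N$ and $\theta_i=\theta_0+i\Delta$. Put $n_i=f_{j-1}^{(N-i)}(1)$ if $j\ge1$, and $n_i=1$ if $j=0$. Starting from $l^0=l$, the procedure does the following for $i=0,\dots,N-1$.
\begin{enumerate}
\item Suppose some $e\in F$ has $|g_e(l^i)|>(2\kappa+2)\Delta$. Form a generalized subnetwork for this period only, by adding $e$ to $\Einf$ if its gap is positive and deleting it from $\Et$ otherwise. Let $l^{i+1}$ be the result of \textsc{Follow} on this subnetwork, with arguments $l^i,\Delta,n_{i+1}$.
\item Otherwise, find $c\in\Omega$ with $\|c-l^i\|\le(K^2+1)\Delta$ whose gaps are zero on $F$, nonnegative on $\Einf$, and nonpositive outside $\Et$. This takes one linear program for each closed cell. Return $c+(N-i)\Delta\, X(c)$.
\end{enumerate}
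If the loop finishes, the procedure returns $l^N$.

We show by induction on $j$ and $i$ that $\|l^i-\ell(\theta_i)\|\le\Delta/n_i$. For $i=0$ this is the hypothesis of the theorem. For $i=N$ it implies the required accuracy.

In the first case, $g_e(\ell(\theta))$ differs from $g_e(l^i)$ by at most $(2\kappa+2)\Delta$ on $[\theta_i,\theta_{i+1}]$. So $\ell$ stays in the smaller subnetwork during this period. Since $n_i=f_{j-1}(n_{i+1})$ and $\Delta\le1$, the recursive call gives the bound for $i+1$.

In the second case, which is the only one when $j=0$, every $e\in F$ has $|g_e(\ell(\theta_i))|\le K\Delta\le1/K$. Lemma~\ref{lem:snap}, applied to $\ell(\theta_i)$, shows that a suitable $c$ exists. Any suitable $c$ satisfies the hypothesis of Lemma~\ref{lem:tube} on $[\theta_i,\theta_N]$. So the error of the returned point is at most $K(K^2+2)\Delta\le T/n$.

The recursion has depth at most $j$, and every loop in it has at most $f_j(n)$ iterations. Apart from recursive calls, each iteration takes at most exponential time and increases encoding lengths at most polynomially. This gives the bound on the running time.
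\end{proof}

\section{Proof of the lower bounds}

\subsection{Part I: From relays to networks}

The capacities come from the following lemma, which is proved in the appendix. Here $\|\cdot\|_2$ is the spectral norm.

\begin{lemma}\label{lem:transport}
Let $C$ be a rational $d\times d$ matrix with $\|C\|_2<1$, and let $o\in\Z^d$. In primitive recursive time we can find a finite set $P\subset\Z^d$ containing $o$, and rationals $\pi(p)>0$ and $c(p,q)\ge0$ for $p,q\in P$, with the following properties. Both $P$ and $\pi$ are invariant under changing the sign of any coordinate, and for all $p\in P$,
\[
\sum_qc(p,q)<\pi(p),\qquad\sum_qc(q,p)<\pi(p),\qquad\sum_qc(p,q)\,q=\pi(p)\,Cp .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Replace $z$ by $Dz$, and $o$ by a positive multiple of $D^{-1}o$ that is integral. We may then assume that $R+R^\top$ is positive definite. The same holds for $M=R^{-1}$, and we have
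\begin{equation}\label{eq:h}
h=Mb-Mz' .
\end{equation}
Choose a small rational $\alpha>0$ with $\|I-\alpha M^\top\|_2<1$. Then choose $m\ge2$ so large that $C=\frac m{m-1}(I-\alpha M^\top)$ also has norm less than $1$. With $\Lambda=m\alpha$,
\begin{equation}\label{eq:C}
I+(m-1)(I-C)=\Lambda M^\top .
\end{equation}
Take $P,\pi,c$ from Lemma~\ref{lem:transport}. Put $\beta=\pi(o)/2$ and $S(\xi)=\max_{0\le\xi'\le\xi}\ip o{z(\xi')}$.

We choose a large rational $W$, and after that a small rational $\eps>0$. Since $h\in[0,1]^d$ and $z$ is constant after time $4$, both $z'$ and $z$ have explicit bounds. So $W$, $\eps$ and all constants hidden in $O(\eps)$ can be computed from the data, without knowing $z$. We now write down labels and flows for $\xi\ge-1$ and check the conditions of Lemma~\ref{lem:verify}.

\paragraph{Nodes and labels.}
The nodes are, in this order: the source $s$; an output node $v^*$; \emph{junctions} $(p,j)$ for $p\in P$, arranged in layers $j=1,\dots,m$; a \emph{selector} $[p,i]$ for each $p\in P$ and each coordinate $i$ with $p_i>0$; a hub $\bar t$; and the sink $t$. We call $v^*$, the junctions and the selectors \emph{inner} nodes. For a selector $[p,i]$, let $\bar p$ be $p$ with the sign of coordinate $i$ changed.

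If $v$ is the $n$-th node, its label is $\ell_v(\xi)=10n+\xi+\varphi_v(\xi)$. For the inner nodes,
\begin{align*}
\varphi_{(p,j)}(\xi)&=\eps\ip p{z(\xi^+)}+\eps Wj\min\{\xi,0\},\\
\varphi_{[p,i]}(\xi)&=\min\{\varphi_{(p,1)}(\xi),\varphi_{(\bar p,1)}(\xi)\},\\
\varphi_{v^*}(\xi)&=\tfrac\eps2\bigl(S(\xi^+)-\ip o{z(\xi^+)}\bigr).
\end{align*}
The other three nodes have $\varphi_v(0)=0$, and the slopes of their labels are as follows. The exact slope at $s$ is defined in \eqref{eq:source} below.
\[
\begin{array}{c|ccc}
&\text{stage 1: }[-1,0]&\text{stage 2: }[0,\frac12]&\text{stage 3: }[\frac12,\infty)\\\hline
\ell_s'&1/2+O(\eps)&7/6+O(\eps)&1+O(\eps)\\
\ell_{\bar t}'&4/3&2/3&1\\
\ell_t'&8/3&4/3&1
\end{array}
\]
Inner labels always have slope $1+O(\eps)$. The first two stages serve to build up queues from the empty network.

\paragraph{Arcs.}
We usually specify a transit time by naming a moment at which the gap of the arc is zero. This moment is $-1$ for \emph{permanent} arcs and $0$ for \emph{late} arcs.
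\begin{itemize}
\item \emph{Layer arcs.} There is a permanent arc from $(p,j)$ to $(q,j+1)$ of capacity $c(p,q)$, whenever this is positive and $j<m$. There is also a permanent arc from $v^*$ to $(-o,1)$ of capacity $\beta$.
\item \emph{Feeds.} A permanent arc from $s$ to each junction $(p,j)$ brings the total capacity of the permanent arcs entering that junction up to $\pi(p)$. A permanent arc from $s$ to $v^*$ has capacity $2\beta$. Let $A$ be the total capacity of the feeds. We add a late arc $st$ of capacity $A$ and set $u_0=2A$.
\item \emph{Wires.} For $j<m$, an arc from $(p,j)$ to $(p,j+1)$ has capacity $1$ and gap zero at time $0$.
\item \emph{Selector arcs.} Arcs of capacity $1$ lead from $(p,1)$ and from $(\bar p,1)$ to $[p,i]$. The transit time of such an arc $vw$ is chosen so that its gap is $\varphi_w-\varphi_v$.
\item \emph{Drains.} Each inner node $v$ has a permanent arc to $\bar t$ of capacity $d_v/2$. It also has a permanent arc to $t$ of capacity $a_v$, and a late arc to $t$ of capacity $d_v/2-a_v$, omitted if this is zero. The numbers $d_v$ and $a_v$ are fixed below.
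\item \emph{Final arcs.} Two arcs lead from $\bar t$ to $t$, each with half the total capacity that enters $\bar t$. One is permanent, and the other has gap zero at time $1/2$. The arc $e^*$ leads from $v^*$ to $t$, has capacity $\beta$, and has gap zero at time $1/2$.
\end{itemize}
The label of the source is defined by
\begin{equation}\label{eq:source}
u_0\ell_s'=\sum_{\text{feeds }e=sv}\nu_e\ell_v'+A\,\ell_t'\cdot\mathbf 1_{\xi>0},
\end{equation}
which agrees with the table. All arcs go forward in the order of the nodes, and $|\varphi_v|\le2$. So the graph is acyclic and the transit times are positive. They are rational and depend on $z$ only through $z(0)$, because $\varphi_{v^*}=0$ up to time $1$.

\paragraph{Signs of the gaps.}
Every permanent arc is queued for all $\xi>-1$. For a layer arc, the gap grows to $\eps W$ in stage 1. It later changes by at most $\eps$ times a constant that does not depend on $W$, so it stays positive if $W$ is large. Up to $O(\eps)$, the gap of a feed grows by $1/2$ in stage 1 and falls by $1/12$ in stage 2. For an arc into $\bar t$ these amounts are $1/3$ and $1/6$. The gap of an arc into $t$ grows in both stages. In stage 3, every gap changes by $O(\eps)$ in total.

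In the same way, late arcs are inactive for $\xi<0$ and queued for $\xi>0$. Wires are inactive for $\xi<0$ and tight afterwards. A selector arc is tight if its tail attains the minimum, and inactive otherwise. The second arc from $\bar t$ to $t$ is inactive before time $1/2$ and tight afterwards. Finally, $e^*$ is inactive before time $1/2$, and afterwards has gap $-\varphi_{v^*}\le0$. In particular, no arc is queued at time $-1$.

As \eqref{eq:relayform} requires, each queued arc $e=vw$ carries $\nu_e\ell_w'$, and inactive arcs carry nothing. The flow leaving $s$ is then correct by \eqref{eq:source}. Flow is conserved at $\bar t$ if we saturate its tight arc in stage 3. It remains to treat the inner nodes.

\paragraph{Flow conservation for $\xi>0$.}
Here $\ell'_{\bar t}+\ell'_t=2$, so the drains of $v$ carry exactly $d_v$ in total. By Lemma~\ref{lem:transport}, the net inflow into $v=(p,j)$ along feeds and layer arcs is
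\[
d_v^0+\eps\pi(p)\ip{(I-C)p}{z'}\ \text{ if }j<m,\qquad d_v^0+\eps\pi(p)\ip p{z'}\ \text{ if }j=m,
\]
where $d_v^0>0$ does not depend on $\eps$. On the wire leaving $(p,j)$ we send
\[
\eps W-\eps\pi(p)\ip{p+(m-1-j)(I-C)p}{z'} .
\]
This is nonnegative if $W$ is large, and it satisfies \eqref{eq:relayform} if $\eps$ is small. The terms involving $z'$ now cancel in all layers $j\ge2$. By \eqref{eq:C}, the net inflow into $(p,1)$ becomes a constant plus $\eps\Lambda\pi(p)\ip p{Mz'}$.

For a selector $v=[p,i]$, set $d_v=\eps\Lambda\pi(p)p_i$. We send $(1-h_i)d_v$ to it from $(p,1)$, and $h_id_v$ from $(\bar p,1)$. Only tight arcs are used, because $\varphi_{(p,1)}-\varphi_{(\bar p,1)}=2\eps p_iz_i$ and $h_i\in H(z_i)$. For any $p\in P$, the selectors together take from $(p,1)$ the amount
\[
\eps\Lambda\pi(p)\Bigl(\sum_{i:\,p_i>0}p_i(1-h_i)+\sum_{i:\,p_i<0}|p_i|h_i\Bigr)=\eps\Lambda\pi(p)\Bigl(\sum_ip_i^+-\ip ph\Bigr).
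\]
By \eqref{eq:h}, this is also a constant plus $\eps\Lambda\pi(p)\ip p{Mz'}$. So the amount left over at each junction $v$ is a constant, equal to $d_v^0+O(\eps)$. We define $d_v$ to be this constant.

For the output node, set $d_{v^*}=\beta$. Its feed brings $2\beta+\eps\beta(S'-\ip o{z'})$, and its layer arc takes $\beta-\eps\beta\ip o{z'}$. This leaves $\eps\beta S'\ge0$ for $e^*$. That is consistent with \eqref{eq:relayform}, because $S$ is locally constant wherever $\varphi_{v^*}>0$.

\paragraph{Flow conservation for $\xi<0$.}
All slopes are constant in this stage. For a selector $v$ we set $a_v=d_v/2$. Its drains then carry $2d_v=O(\eps)$, which we send to it along a tight selector arc. At any other inner node $v$, the amount left for the drains is a constant of the form $d_v+O(\eps)$. The drains carry $\frac23d_v+\frac83a_v$. Equating the two defines $a_v=d_v/8+O(\eps)$, which lies in $(0,d_v/2)$.

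\paragraph{The travel time.}
Every node other than $s$ receives flow, so Lemma~\ref{lem:verify} applies. For $\xi>4$ all slopes equal $1$. The flow then respects the capacities, has value $u_0$, and saturates the arcs leaving $s$. So $u_0$ is the minimum cut capacity.

The flow entering $t$ equals $u_0\ell_s'$. In stage 2 it is a known rational constant, so we can compute $T_0=\ell_t(1/2)-\ell_s(1/2)$. In stage 3 it is a constant plus $\eps\beta S'$, and the times $\xi>4$ show that this constant is $u_0$. Hence $\ell_t-\ell_s=T_0-\gamma S$ throughout stage 3, where $\gamma=\eps\beta/u_0$. The parameter $\xi=4$ corresponds to a departure time $\theta<5$.

No arc at $v^*$ other than $e^*$ is tight, except at times $-1$ and $0$. So the labels determine the flow on $e^*$, and its total is $\eps\beta S(4)$ in every equilibrium.
\end{proof}

\subsection{Part II: Computing with relays}

We build the system of Theorem~\ref{thm:machine} block by block, together with a solution. We never need to prove that this solution is unique.

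A \emph{signal} is a rational affine combination of the functions $h_i$ constructed so far. We may append new coordinates with equations
\[
\tilde z'=(\text{a vector of signals})-\tilde R\tilde h ,
\]
where $\tilde R$ is dissipative. This does not affect the old coordinates. The combined matrix is block triangular, and it is dissipative: multiply the diagonal weights of the new block by a sufficiently small factor. New coordinates start at zero unless we say otherwise.

\paragraph{Clocks.}
A \emph{pulse} of length $L$ is an interval $[\xi,\xi+L]$, and its \emph{window} is $[\xi,\xi+4L/3)$. A \emph{train} is a family of pulses, well-ordered in time, whose windows are disjoint. It is \emph{available} if the indicator function of the union of its pulses is a signal.

The relay $z'=-h$ with $z(0)=n$ has $h=\mathbf 1_{[0,n]}$. So the single pulses $[0,1]$ and $[2,3]$ are each available.

Now let $a$ be the indicator of an available train, and let $\alpha\in[1,4/3]$ be rational. The relay $z'=\alpha a-h$ rises to $(\alpha-1)L$ during a pulse $[\xi,\xi+L]$, and is back at zero at time $\xi+\alpha L$. So its $h$ is the indicator of the intervals $[\xi,\xi+\alpha L]$. We call this relay a \emph{stretcher}.

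\begin{lemma}[Splitting]\label{lem:split}
Suppose a train is available. By appending relays we can make available a train in which each pulse of length $L$ is replaced by an infinite sequence of pulses of lengths $L/81,L/81^2,\dots$. Their windows lie inside the old window and after the old pulse.
\end{lemma}
\begin{proof}
Let $a$ be the indicator of the train. By using a stretcher, we make the indicator $\bar a$ of the intervals $[\xi+L,\xi+L+L/54]$ a signal. Write $\sigma_i=2h_i-1$, and append
\[
z_1'=\tfrac{28}{27}a-\sigma_1-2\sigma_2,\qquad z_2'=-2a+2\sigma_1-\sigma_2,\qquad z_3'=11\bar a+13(\sigma_1-a)-24h_3 .
\]
The first two relays form a dissipative block, and so does the third.

During a pulse of length $L$, take $\sigma=(1,0)$ and $h_3=0$. This leads from $0$ to $(r,0,0)$, where $r=L/27$. After the pulse, the solution continues as follows.
\[
\begin{array}{ccccc}
\sigma&h_3&\text{velocity}&\text{duration}&\text{endpoint}\\\hline
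(1,1)&1&(-3,1,0)&r/3&(0,\ r/3,\ 0)\\
(-1,1)&0&(-1,-3,-2)&r/9&(-r/9,\ 0,\ -2r/9)\\
(-1,-1)&0&(3,-1,-2)&r/27&(0,\ -r/27,\ -8r/27)\\
(1,-1)&0&(1,3,24)&r/81&(r/81,\ 0,\ 0)
\end{array}
\]
This turn takes time $40r/81$, and it then repeats with $r/81$ in place of $r$. All turns together take time $r/2=L/54$, which is exactly the time for which $\bar a=1$. At all other times we take $z=0$, $\sigma=0$ and $h_3=0$.

The new train has indicator $h_3$. Its first pulse has length $r/3=L/81$. The window of this pulse has length $4r/9<40r/81$, so the windows are disjoint.
\end{proof}

\paragraph{Programs.}
A \emph{program} consists of a dissipative matrix $R$, rational \emph{drifts} $b^1,\dots,b^m$, and a rational $U>0$. A \emph{run of length $L$} is a Lipschitz curve $y\ge0$ made of $m$ \emph{steps}, each of duration $L$, such that almost everywhere in step $j$,
\[
y'=b^j+Ru,\qquad 0\le u_i\le U,\qquad u_iy_i=0 .
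\]
So a coordinate of $y$ that has reached zero may \emph{push}, in the direction of its column of $R$.

Given an available train, differences of stretchers give signals $a_1,\dots,a_m$ that divide each interval $[\xi+L,\xi+4L/3]$ into $m$ equal parts. Append the block
\[
z'=-3m\Bigl(\sum_jb^ja_j+URh\Bigr).
\]
Put $z=-y$ and $h=u/U$. Then we obtain a solution by performing one run of length $L$ for each pulse of length $L$, sped up by the factor $3m$, and setting $u=0$ at all other times. We choose the runs one after another along the well-order. Velocities are bounded, so the curve extends continuously to each accumulation point. We say that the program is \emph{executed on} the train.

\paragraph{The machine.}
Encode a configuration with counter values $n_1,n_2,\dots$ by the vector consisting of a $1$, the indicator vector of the current instruction, and the numbers $2^{-n_1},2^{-n_2},\dots$. The next lemma is standard in the theory of neural networks (compare~\cite{SS95}). The appendix contains a proof.

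\begin{lemma}\label{lem:relu}
From a counter machine we can construct rational matrices $N_0,N_1,N_2$ such that the map $v\mapsto(N_2(N_1(N_0v)^+)^+)^+$ sends the code of each configuration to the code of its successor.
\end{lemma}

Multiply each $N_i$ by $81^{-g}$, where $g\ge1$ is so large that the absolute values of the entries of each matrix then sum to at most $1/81$. This is the integer $g$ of Theorem~\ref{thm:machine}.

\begin{lemma}\label{lem:trace}
By appending relays we can obtain a nondecreasing function $\eta$, with $\eta(0)=0$, whose derivative is a signal that vanishes outside $[1,2]$. If the machine never halts, then $\eta=0$. If it halts after $T$ steps, then $\eta(2)\ge81^{-1-3gT}$.
\end{lemma}
\begin{proof}
We describe a program in terms of three vectors $v^0,v^1,v^2$ and three scalar margins $w_0,w_1,w_2$, with indices modulo $3$. Its state consists of the vectors
\[
y^i=v^i-N_{i-1}v^{i-1}+w_i\mathbf 1 .
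\]
Let $R$ be the matrix by which $y$ depends on $v$. It is dissipative, since $\|R-I\|_2<1$. A drift can prescribe any constant rates of change for $v$ and $w$. Pushing adds $u$ to $v'$, so an entry of $v$ may be raised whenever the corresponding entry of $y$ is zero. We take $U=1$.

A run of length $L$ starts with all margins equal to $L$, with $v^1=0$ and $v^2=0$, and with $0\le v^0\le L\mathbf 1$. For $i=0,1,2$ in turn, it performs five steps. When these begin, only $v^i$ can be nonzero.
\begin{enumerate}
\item Lower $w_{i+1}$ to $0$. Pushing keeps $v^{i+1}=(N_iv^i-w_{i+1}\mathbf 1)^+$, which ends at $(N_iv^i)^+$.
\item Raise $w_{i+1}$ back to $L$.
\item Lower $w_i$ to $0$. No pushing is needed, since $v^{i-1}=0$. Now $y^i=v^i$.
\item Give all entries of $v^i$ the drift $-1$. Each falls to zero and is held there by pushing.
\item Raise $w_i$ back to $L$.
\end{enumerate}
A last step lowers all margins to $L/81$. Throughout the run, all entries of $v$ lie in $[0,L]$, so $\|N_iv^i\|\le L/81$. Hence every $y^i$ whose margin is at least $L/81$ is nonnegative, and the above is indeed a run. It ends in a valid starting state for a run of length $L/81$.

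Split the pulse $[0,1]$ once, and execute this program on the resulting train. Start with margins $1/81$, and with $v^0$ equal to $1/81$ times the initial code. After $T$ pulses, $v^0$ is $81^{-1-3gT}$ times the code of the configuration after $T$ steps.

Let $\chi$ be the entry of $v^0$ that belongs to the halting instruction. If the machine never halts, then $\chi$ is identically zero. The derivative $\chi'$ is a signal, and it is bounded by some rational $U'>0$. Let $\eta$ be the running maximum of $\chi$. The relay $z'=\chi'-U'h$ has the solution $z=\chi-\eta$, with $\eta'=U'h$. So $\eta'$ is a signal.
\end{proof}

\paragraph{The amplifier.}
Pushing in oblique directions can magnify small differences. This effect underlies the examples of non-uniqueness for the Skorokhod problem in~\cite{BE91}. We need it in a form in which short pulses do little harm.

\begin{lemma}\label{lem:amp}
For every integer $G\ge2$ there is a program with the following property. For all $x\ge0$ and $L>0$, it has a run of length $L$ from $(x,0,0)$ to a point $(\tilde x,0,0)$ with
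\[
\tilde x\ge(G-1)\min\{x,L\}\qquad\text{and}\qquad\tilde x\ge x-2L .
\]
If $x=0$, then $\tilde x=0$.
\end{lemma}
\begin{proof}
Let $R$ have the columns $(1,-1,0)$, $(G,1,-1)$ and $(0,G,1)$, and let $U=G$. For $D=\mathrm{diag}(1,G,G^2)$ we have $DR+R^\top D=2D$, so $R$ is dissipative.

By scaling we may assume $L=1$. Put
\[
a=\min\{x,1\},\qquad \hat x=(x-(G+1)a)^+,\qquad p=((G+1)a-x)^+ ,
\]
and note that $0\le p\le G$. In each step below, $u$ takes its first value until the stated event occurs, and its second value from then on. The $e_i$ are the unit vectors.
\[
\begin{array}{ccccl}
\text{drift}&u&\text{event}&\text{then }u&\text{state at the end of the step}\\\hline
(-1,1,0)&0&y_1=0&e_1&(x-a,\ a,\ 0)\\
(0,-1,1)&0&y_2=0&e_2&(G+\hat x-p,\ 0,\ a)\\
(-G,G,0)&0&y_1=0&Ge_1&(\hat x,\ G-p,\ a)\\
(0,-G,G)&0&y_2=0&Ge_2&(\hat x+Gp,\ 0,\ G+a-p)\\
(0,-G,-1)&Ge_2&y_3=0&e_3&(\hat x+Gp+\frac{G^2(G+a-p)}{G+1},\ 0,\ 0)\\
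(-\frac{G^3}{G+1},0,0)&0&\text{none}&&(\hat x+\frac{Gp+G^2a}{G+1},\ 0,\ 0)
\end{array}
\]
So $\tilde x\ge\hat x+(G-1)a$. Both inequalities follow, because $\hat x\ge0$ and $\hat x\ge x-(G+1)a$. If $x=0$, then $a=\hat x=p=0$.
\end{proof}

Split the pulse $[2,3]$ a total of $k+1$ times. The resulting pulses are indexed by the vectors $c\in\Z_{\ge0}^{k+1}$, and they occur in lexicographic order. Pulse $c$ has length $81^{-(k+1+|c|)}$, where $|c|$ is the sum of the entries of $c$. We execute the amplifier on this train, with $G=2\cdot4^{k+1}+82$. We write $x$ for the value of $y_1$ between runs.

\begin{claim}\label{cl:persist}
Let $a>0$. If $x\ge a$ just before the run for some pulse of length at least $a$, then $x\ge81a$ from the end of that run on.
\end{claim}
\begin{proof}
We first show that in a train obtained by splitting one pulse $j$ times, any set of consecutive pulses shorter than $a$ has total length at most $4^ja$. This is clear for $j=0$. A train for $j+1$ is a sequence of trains for $j$, and a consecutive set meets at most two of these without containing them. Those that it contains have total length at most $(81/80)^{j+1}$ times the length of their first pulse. So the total is at most $(2\cdot4^j+2^{j+1})a\le4^{j+1}a$.

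Only finitely many pulses have length at least $a$. If $x\ge a$ before one of them, then $x\ge(G-1)a$ after it. Until the next such pulse, or forever if there is none, $x$ loses at most $2\cdot4^{k+1}a$ by Lemma~\ref{lem:amp}. So it stays at least $81a$, and the argument repeats.
\end{proof}

The next claim is the classical source of Ackermannian lower bounds for descending sequences; see for example~\cite{FFSS11}.

\begin{claim}\label{cl:chain}
There is a lexicographically decreasing sequence $c^{k+1}>c^{k+2}>\dots>c^N=0$ in $\Z_{\ge0}^{k+1}$ with $N\ge\Ack(k)$ and $|c^n|\le n$ for all $n$.
\end{claim}
\begin{proof}
Let $e_0<\dots<e_k$ be the unit vectors, and call $n-|c^n|$ the \emph{reserve} of the term $c^n$. We show that from a term $c+e_j$ with reserve $r\geq 0$ we can descend to $c$, arriving with reserve at least $A_j(r)$ and keeping all reserves nonnegative. For $j=0$ one step suffices. For $j\ge1$, step to $c+(r+1)e_{j-1}$, which has reserve $1$. Then apply the statement for $j-1$ a total of $r+1$ times. The final reserve is at least $A_{j-1}^{(r+1)}(1)=A_j(r)$. The claim follows by starting from $c^{k+1}=e_k$, which has reserve $k$.
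\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:machine}]
Take the relays of Lemma~\ref{lem:trace}, and two copies of the amplifier, both executed on the train above and both starting at zero. Add the signal $\eta'$ to the equation for $y_1'$ in the first copy. Before the first run, this copy then has $x=\eta(2)$, while the second has $x=0$. Choose $o$ so that $\ip oz$ is $y_1$ in the first copy minus $y_1$ in the second. This difference vanishes on $[0,1]$, and the whole solution is constant after time $4$.

If the machine never halts, the two copies follow the same curve, which gives (i). In every case the second copy ends at zero. So the final value of $\ip oz$ is the final value of $x$ in the first copy. If the machine halts, then $\eta(2)>0$, and Claim~\ref{cl:persist} with a small enough $a$ gives (ii).

For (iii), put $a_n=81^{-(k+1+n)}$ and take the sequence of Claim~\ref{cl:chain}. The pulses $c^N,c^{N-1},\dots,c^{k+1}$ occur in this order, $c^N$ is the first pulse of the train, and $c^n$ has length at least $a_n$. By Lemma~\ref{lem:trace}, $\eta(2)\ge81^{-1-\Ack(k)}\ge a_N$. By Claim~\ref{cl:persist}, if $x\ge a_n$ before pulse $c^n$, then $x\ge a_{n-1}$ ever after. So the final value of $x$ is at least $a_k=81^{-(2k+1)}$.
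\end{proof}

\subsection{Putting it all together}

Multiplying $u_0$ and all capacities by a common factor does not change the labels. Multiplying all transit times by $\lambda>0$ replaces $\ell(\theta)$ by $\lambda\ell(\theta/\lambda)$. So the instances of Theorem~\ref{thm:embed} can be scaled to have integer data and an integer value $T_0$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Given a counter machine, apply Theorem~\ref{thm:machine} with $k=0$, and then Theorem~\ref{thm:embed}. The travel time for $\theta\ge5$ equals $T_0$ if and only if the machine never halts. The arc $e^*$ is used if and only if it halts. It remains to scale the instance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For the upper bound we may assume $\theta>0$. Choose $n=\lceil\max\{K,\theta,\theta/\eps\}\rceil$ and call $\textsc{Follow}(E,\emptyset,\ell(0),\theta,n)$. The hypotheses of Theorem~\ref{thm:follow} hold trivially. To bound the time, we check that $f_j(n)\le A_{2j+4}(n)$ for all $n\ge K$. For $j=0$ we have $f_0(n)\le n^5\le A_4(n)$. For $j\ge1$ and $i=2j+2$, induction gives
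\[
f_j(n)\le n^5A_i^{(n^5)}(n)\le A_i^{(n^5+1)}(n)\le A_{i+1}(n^5+n)\le A_{i+2}(n).
\]
So the running time is Ackermannian. Taking $\eps=1/3$ decides \textsc{Travel Time}.

For hardness, fix a language in \textsc{Ackermann}. Given an input word, construct a counter machine that simulates the decision procedure on this word, halts if it accepts, and loops forever otherwise. The simulation has elementary overhead. So we can compute, in primitive recursive time, a number $k$ such that the machine halts within $\Ack(k)/(3g)$ steps if it halts at all.

Apply Theorems~\ref{thm:machine} and~\ref{thm:embed}. The travel time at $\theta=5$ equals $T_0$ if the word is rejected, and is at most $T_0-\gamma\,81^{-(2k+1)}$ if it is accepted. Scaling makes all data integral and makes this difference at least $1$.
\end{proof}

\section{Conclusion}

Travel times in a single-commodity Nash flow over time with constant inflow cannot be tested for equality by any algorithm, and approximating them is Ackermann-complete. At the level of complexity classes, the induction on hyperplanes of~\cite{OSV26} therefore gives an optimal algorithm.

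The hard instances are very large, and they rely on exact relations between capacities. For the steady state some such degeneracy is necessary, since the linear program of~\cite{CCO22} handles generic capacities. Our results do not determine the complexity of the transient behavior of randomly perturbed instances. Nor do they cover restricted topologies, such as series-parallel networks. These seem the natural places to look for efficient algorithms.

\appendix
\section{Omitted proofs}

\begin{proof}[Proof of Lemma~\ref{lem:snap}]
We may assume $F\neq\emptyset$. Minimizing $\max_{e\in F}|g_e|$ over the closed cell is a linear program of polynomial size. So its value is either zero or larger than $1/K$, and the point $l$ shows that it is zero.

We now use the following case of~\cite[Theorem~10.5]{Sch86}. If $B$ is totally unimodular with $n$ columns, and the systems $Bx\le b$ and $Bx\le b'$ are both feasible, then every solution of the first is within $n\|b-b'\|$ of a solution of the second. Our constraints bound differences of coordinates, so their matrix is totally unimodular. Comparing the constraints $|g_e|\le r$ with $|g_e|\le0$, for $e\in F$ and within the closed cell, gives a point $c$ with $\|c-l\|\le|V|r\le Kr$.
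\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
Choose a rational $\delta\in(0,1/3)$ with $\|C\|_2\le1-3\delta$. In a singular value decomposition of $C/(1-3\delta)$, replace each singular value by a random sign with that mean. This gives a random orthogonal matrix $O$ with $(1-3\delta)\,\mathbb E O=C$.

Let $Y$ be uniform in the Euclidean ball of radius $r$ about the origin, independently of $O$. Write $[Y]$ for the nearest lattice point. Let $\pi$ be the distribution of $[Y]$ and $P$ its support. Both are invariant under sign changes and permutations of the coordinates. Hence $\sum_q\pi(q)q=0$ and $\sum_q\pi(q)qq^\top=\sigma^2I$, where $\sigma\ge r/\sqrt{d+2}-1/2$.

The distribution $c_0(p,q)=\Pr([Y]=p,\,[OY]=q)$ has both marginals equal to $\pi$. We always have $\|[OY]-O[Y]\|_2\le\sqrt d$. So the vector
\[
\zeta_p=Cp-(1-3\delta)\,\mathbb E\bigl([OY]\bigm|[Y]=p\bigr)
\]
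has Euclidean length at most $\sqrt d$. Choose $r\geq\sqrt{d+2}$ so large that $o\in P$ and
\[
\sqrt d\,(r+\sqrt d)\le\delta\bigl(r/\sqrt{d+2}-1/2\bigr)^2 .
\]
Then $|\ip{\zeta_p}q|\le\delta\sigma^2$ for all $p,q\in P$. Define
\[
c(p,q)=(1-3\delta)\,c_0(p,q)+\pi(p)\pi(q)\bigl(\delta+\ip{\zeta_p}q/\sigma^2\bigr).
\]
The last factor lies in $[0,2\delta]$. So $c\ge0$, and its row and column sums at $p$ are at most $(1-\delta)\pi(p)$. The second summand contributes $\pi(p)\zeta_p$ to $\sum_qc(p,q)q$, which gives the required identity.

For this set $P$, the conditions on $\pi$ and $c$ in the lemma form a system of rational linear equations and inequalities, some of them strict. We have shown that it has a real solution. So it has a rational one, and linear programming finds it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:relu}]
Let $q_i$ be the indicator of instruction $i$, and let $x_j=2^{-n_j}$. The code contains the entry $1$, so affine functions of it are linear. Nonnegative entries can be copied from one layer to the next.

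The first layer copies the code and computes $\zeta_j=(2x_j-1)^+$. This is $1$ if counter $j$ is zero, and $0$ otherwise.

A branching instruction has two \emph{transitions}, and every other instruction has one. To a transition $\omega$ of instruction $i$ we associate a linear form $p_\omega$. It is $q_i$ if the instruction does not branch. If the instruction tests counter $j$, the form is $q_i+\zeta_j-1$ for the zero branch and $q_i-\zeta_j$ for the other. So $p_\omega=1$ for the transition that is taken, and $p_\omega\le0$ for all others.

The second layer copies the entry $1$ and computes $p_\omega^+$ and $(x_j+p_\omega-1)^+$ for all $\omega$ and $j$. These equal $1$ and $x_j$ for the transition that is taken, and they vanish otherwise.

The third layer copies the entry $1$. It computes the new $q_i$ as the sum of $p_\omega^+$ over the transitions that lead to instruction $i$. It computes the new $x_j$ as the sum over $\omega$ of $(x_j+p_\omega-1)^+$, weighted by $1/2$, $2$ or $1$ according to whether $\omega$ increments counter $j$, decrements it, or leaves it unchanged.
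\end{proof}

\end{document}
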